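\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{exem}{Example}

\newcommand{\G}{\Gamma}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\acts}{\curvearrowright}
\newcommand{\eps}{\varepsilon}

\title{Co-amenability and uniqueness in percolation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the uniqueness transition of Bernoulli percolation is sharp on every non-amenable unimodular transitive graph. Unless there is a unique infinite cluster, the probability that a random walk lies at time $n$ in the cluster it started from decays exponentially in $n$. The same holds for every insertion-tolerant factor of i.i.d. In the language of orbit equivalence, the cluster equivalence relation is never co-amenable in the non-uniqueness phase. It follows that there is uniqueness at $p_u$ if and only if the correlation length along the walk diverges there. Finally, we show that on a Cayley graph this can happen only if the group has non-zero first cohomology in some tempered representation.
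\end{abstract}

\section*{Introduction}

Bernoulli percolation on a non-amenable transitive graph has two thresholds: infinite clusters appear at $p_c$, and they merge into one at $p_u$. That $p_c<p_u$ was conjectured in \cite{bs}, and a proof is given in the recent preprint \cite{oai}. The first transition is \emph{sharp}: connection probabilities decay exponentially all the way up to $p_c$ \cite{ab,men}. For the second one, the general result is the theorem of Lyons and Schramm \cite{ls} that, without uniqueness, connection probabilities have infimum zero. It is deduced from the indistinguishability of infinite clusters and gives no rate. No rate can hold in all directions, since a copy of $\Z^2$ in the graph may percolate well before $p_u$. One therefore measures the decay in a typical direction, that of a simple random walk $(W_n)$ independent of the percolation.

Orbit equivalence offers a way to make such statements quantitative. Clusters define an equivalence relation \cite{gab}, and Martineau \cite{mar} showed how indistinguishability improves to an asymptotic version of itself, which corresponds to strong ergodicity. Here we treat in the same spirit the fact behind the theorem of Lyons and Schramm: among infinitely many infinite clusters, none can be selected invariantly. Its asymptotic version says that the cluster relation is not \emph{co-amenable}. Ab\'ert, Fr\k{a}czyk and Hayes \cite{afh} introduced the co-spectral radius of this relation and the threshold, at most $p_u$, at which it reaches $1$.

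In this paper, we prove that this threshold equals $p_u$. More precisely, on every non-amenable unimodular transitive graph and for every $p\in(0,1)$,
\[
\text{either the infinite cluster is unique, or}\quad \Pp_p[W_0\lr W_n]\le e^{-\kappa(p)n}\ \text{ with }\kappa(p)>0.
\]
This is Corollary~\ref{bernoulli}. It is a case of Theorem~\ref{decay}, which also covers random-cluster measures and walks on subgroups. It rests on Theorem~\ref{main}, which assumes only insertion-tolerance and the absence of long-range order.

Exponential decay was known at $p_c$, by a lemma of Schramm \cite{koz}, and more generally under the $L^2$-boundedness condition \cite{hut}, which holds slightly above $p_c$ by \cite{oai}. Up to $p_u$, it was known for special graphs, such as planar hyperbolic ones \cite{lal} and $T\times\Z^d$ \cite{hp2}. The best general result we know of is due to Hutchcroft and Pan \cite{hp}, who answered a question of \cite{ls} by showing that the walk visits each cluster finitely often.

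We then turn to the question, raised in \cite{bs}, of uniqueness \emph{at} $p_u$. Uniqueness holds there for planar hyperbolic graphs \cite{bs2}. It fails for non-amenable products \cite{sch,per}, for Kazhdan groups \cite{ls}, and for the groups considered in \cite{gtd,hp}. A conjecture in \cite{hp} relates its failure to the vanishing of the first $\ell^2$-Betti number. Using sharpness, we prove in Theorem~\ref{threshold} that uniqueness fails at $p_u$, on every Cayley graph, as soon as the first cohomology vanishes in all \emph{tempered} representations. This one condition covers Kazhdan groups, products of two non-amenable groups, and all lattices, uniform or not, of $\mathrm{SO}(n,1)$ for $n\geq4$ and $\mathrm{SU}(n,1)$ for $n\geq 2$. It is stronger than the vanishing of the $\ell^2$-Betti number, so we do not settle the conjecture. We do not treat non-unimodular graphs either.

\vspace{0.3cm}

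Section~\ref{first} gathers the background from measured group theory and Section~\ref{second} the background from percolation. Section~\ref{third} contains the new results. No proof depends on \cite{oai}.

\subsubsection*{Terminology}

A function whose arguments are configurations, vertices or clusters is called \emph{invariant} if it is Borel and unchanged when the group acts on all its arguments at once. For functions on a countable set, $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the usual norms.

\section{Measured group theory}\label{first}
\setcounter{subsection}{-1}

The facts recalled in this section are standard; see \cite[Chapters 6 and 8]{lp} and \cite{bhv}.

\subsection{Generalities on unimodular actions}

Let $\Gr=(V,E)$ be a connected locally finite graph, with distance $d$. Let $\G$ be a closed unimodular group of automorphisms of $\Gr$. Fix a vertex $\rho$ and set $O:=\G\cdot\rho$. Fix a $\G$-invariant, symmetric, irreducible Markov kernel $\mu$ on $O$ such that $\mu(\rho,\cdot)$ has finite support. Let $(W_n)$ be the associated walk started at $\rho$. It is always independent of the other random objects.

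\begin{exem}
In the \emph{transitive case}, $O=V$ and $(W_n)$ is simple random walk. This includes a finitely generated group acting on one of its Cayley graphs. One may also take for $\G$ any finitely generated subgroup of such a group.
\end{exem}

\begin{thm}[Mass Transport Principle]
Let $f:V\times V\to[0,\infty]$ be invariant and let $w\in V$. Then
\[
\sum_{u\in O}f(u,w)=c_w\sum_{z\in\G\cdot w}f(\rho,z),
\]
where $c_w\in(0,\infty)$ is the ratio of the Haar measures of the stabilizers of $w$ and $\rho$. In particular, $c_w=1$ for $w\in O$.
\end{thm}

As a consequence, the walk is reversible: $\Ee f(W_0,W_1)=\Ee f(W_1,W_0)$ for every such $f$.

\subsection{Amenability}

\begin{thm}\label{reiter}
The following assertions are equivalent:
\begin{itemize}
\item the group $\G$ is amenable,
\item there are invariant Markov kernels $\zeta$ on $O$ for which $\Ee\|\zeta(W_0,\cdot)-\zeta(W_1,\cdot)\|_1$ is arbitrarily small,
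\item the norm $r$ of $\mu$ on $\ell^2(O)$ equals $1$.
\end{itemize}
In the transitive case, they hold if and only if the graph $\Gr$ is amenable.
\end{thm}

\textsc{From now on, $\G$ is assumed to be non-amenable.}

\subsection{Spectral gap}

\begin{defi}
A measure-preserving Borel action $\G\acts(X,\Pp)$ on a standard probability space has \emph{spectral gap} if there is a constant $C$ such that every invariant $f:X\times O\to\R$ with $f(\cdot,\rho)\in L^2$ satisfies
\begin{equation}\label{poincare}
\operatorname{Var} f(x,\rho)\le C\,\Ee\big[(f(x,W_0)-f(x,W_1))^2\big].
\end{equation}
\end{defi}

Spectral gap implies strong ergodicity.

\begin{exem}
The shift on i.i.d.\ labels indexed by vertices or edges has spectral gap (see e.g.\ \cite{ln}). Indeed, $\G$ permutes the non-constant elements of a product basis of $L^2(X)$ with compact stabilizers. The functions of mean zero thus form a subrepresentation of a multiple of the regular one, and \eqref{poincare} holds with $C=\frac1{2(1-r)}$.
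\end{exem}

\subsection{Co-amenability}\label{coam}

Let $S\subset R$ be measure-preserving countable Borel equivalence relations. One says that $S$ is \emph{co-amenable} in $R$ if one can attach to each point $x$, in a Borel way, probability measures $\xi_n(x)$ on the set of $S$-classes contained in $[x]_R$ so that $\|\xi_n(x)-\xi_n(\phi(x))\|_1\to0$ in measure, for every $\phi$ in the full group of $R$.

Our model is a folklore fact about subgroups: in a non-amenable group, a subgroup of infinite index whose intersections with its other conjugates are amenable is not co-amenable. We will show that clusters behave like the cosets of such a subgroup.

\subsection{Tempered representations}\label{tempered}

In this subsection, $\G$ is a finitely generated group and $\lambda$ is its regular representation. A unitary representation $\sigma$ is \emph{tempered} if $\|\sigma(f)\|\le\|\lambda(f)\|$ for every $f\in\mathbb C[\G]$. By Fell's absorption principle, the tensor product of any representation with a multiple of $\lambda$ is a multiple of $\lambda$, hence tempered.

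\begin{defi}
We say that $\G$ has \emph{no tempered cohomology} if $H^1(\G,\sigma)=0$ for every tempered $\sigma$. This means that every map $b$ satisfying $b(\gamma\eta)=b(\gamma)+\sigma(\gamma)b(\eta)$ has the form $b(\gamma)=\sigma(\gamma)z-z$.
\end{defi}

\begin{exem}
This holds in the following cases.
\begin{itemize}
\item The group is finitely presented and the Laplacian on the $\ell^2$ $1$-cochains of its Cayley complex is invertible. The Laplacian then stays invertible in every tempered representation.
\item The group has property (T), or is the product of two non-amenable groups.
\item The group is a lattice in $\mathrm{SO}(n,1)$ with $n\ge4$ or in $\mathrm{SU}(n,1)$ with $n\ge2$. By Shalom \cite{sha}, its first cohomology is computed by induction to the Lie group, and no tempered representation of the latter has non-zero first cohomology.
\end{itemize}
The definition says nothing useful about $\mathbb F_2\times\Z$ or about uniform lattices of $\mathrm{SO}(3,1)$, which do have tempered cohomology.
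\end{exem}

\section{Percolation}\label{second}

\subsection{General definitions}

Following \cite{gab,mar}, a \emph{generalized percolation} is a measure-preserving action $\G\acts(X,\Pp)$ together with an equivariant Borel map $\pi:X\to\{0,1\}^E$. The \emph{clusters} are the components of the subgraph $\pi(x)$. We write $\C(v)$ for the cluster of $v$, $u\lr v$ for $\C(u)=\C(v)$, and $N_\infty$ for the number of infinite clusters. When $X$ is a space of i.i.d.\ labels, we speak of a \emph{factor of i.i.d.}

The percolation is \emph{insertion-tolerant} if, for the law of $\pi(x)$, opening a given edge maps every event of positive probability to an event of positive probability.

\begin{exem}
Given i.i.d.\ uniform labels $(U_e)$, let $\pi_p$ open the edges with $U_e<p$. For $p>0$, this is an insertion-tolerant factor of i.i.d., called \emph{Bernoulli percolation}. We denote its law by $\Pp_p$. In the transitive case, $N_\infty$ is $\Pp_p$-almost surely constant, and $p_u:=\inf\{p:\Pp_p[N_\infty=1]=1\}$. The free and wired random-cluster measures with $q\ge1$ and $p>0$ are also insertion-tolerant factors of i.i.d.\ \cite{hjl}.
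\end{exem}

\begin{thm}[Lyons--Schramm, \cite{ls}]\label{ls}
In the transitive case, an insertion-tolerant percolation has $N_\infty\in\{0,1,\infty\}$ almost surely. Its infinite clusters are indistinguishable: for every invariant property of a configuration and one of its clusters, almost surely, all infinite clusters satisfy it or none does.
\end{thm}

\subsection{Fields}

Let $\mathfrak C(x)$ be the set of clusters that meet $O$. A \emph{field} is an invariant real function $\xi(x,v,K)$, where $v\in O$ and $K\in\mathfrak C(x)$. We write $\xi(v)$ for the random vector $\xi(x,v,\cdot)$ and $\xi(v,K)$ for its coordinates. The fields with $\Ee\|\xi(\rho)\|_2^2<\infty$ form a Hilbert space $\mathcal H$. Set
\[
M\xi(v):=\sum_w\mu(v,w)\,\xi(w)\qquad\text{and}\qquad\delta(v,K):=1_{v\in K}.
\]
By reversibility, $M$ is a self-adjoint contraction of $\mathcal H$. It preserves non-negativity, and
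\begin{equation}\label{energy}
\Ee\|\xi(W_0)-\xi(W_1)\|_2^2=2\langle\xi-M\xi,\xi\rangle,\qquad
\tau_n:=\Pp[W_0\lr W_n]=\langle M^n\delta,\delta\rangle.
\end{equation}
The vector $M^n\delta(\rho)$ is the law of $\C(W_n)$ given $x$.

\subsection{Long-range order}

The sequence $\tau_{2n}=\|M^n\delta\|^2$ is non-increasing. We say that there is \emph{long-range order} if its limit is positive. The next proposition is a form of the theorem on connection probabilities in \cite{ls}, with the same proof.

\begin{prop}\label{lro}
In the transitive case, an insertion-tolerant percolation with $\Pp[N_\infty=1]=0$ has no long-range order.
\end{prop}

\begin{proof}
We may take $X=\{0,1\}^E$. By the spectral theorem, $M^{2n}\delta$ converges to a non-negative field $\xi$ fixed by $M^2$, and $\|\xi\|^2=\lim\tau_{2n}$. Assume that $\xi\ne0$. The field $\xi+M\xi$ is non-zero and fixed by $M$, so by \eqref{energy} it does not depend on $v$. When it does not vanish, it is maximal on a finite non-empty set of clusters. These clusters are infinite, because the Mass Transport Principle forbids selecting invariantly a finite non-empty set of vertices. By indistinguishability, they are all the infinite clusters. Thus $0<N_\infty<\infty$ with positive probability, which contradicts Theorem~\ref{ls} and our assumption.
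\end{proof}

\section{Co-amenability and uniqueness}\label{third}
\setcounter{subsection}{-1}

\subsection{The dictionary}

\begin{defi}
A \emph{selection} is a field $\xi$ such that $\xi(v)$ is always a probability measure on $\mathfrak C(x)$. Its \emph{boundary} is
\[
\partial\xi:=\Ee\|\xi(W_0)-\xi(W_1)\|_1.
\]
We denote by $h$ the infimum of $\partial\xi$ over all selections.
\end{defi}

When $\G$ is countable and acts freely on $X$, let $R$ be its orbit relation and $R_{cl}\subset R$ the cluster relation. The table below extends that of \cite{mar}. It is only a guide: all proofs are written in the language of its right column.

\begin{center}
\begin{tabular}{|c|c|}
\hline
Orbit equivalence & Percolation\\
\hline
$R_{cl}$-classes in an $R$-class & clusters\\
$R_{cl}$ is co-amenable in $R$ & $h=0$\\
co-spectral radius of $R_{cl}$ & $\lim\tau_{2n}^{1/2n}$\\
intersection of $R_{cl}$ with a conjugate & contacts between two clusters\\
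hyperfiniteness of this intersection & Lemma~\ref{blocks}\\
\hline
\end{tabular}
\end{center}

\subsection{A lemma on pairs of clusters}

Let $K$ and $K'$ be distinct elements of $\mathfrak C(x)$. A \emph{contact} of $(K,K')$ is a pair $(a,b)\in(K\cap O)\times(K'\cap O)$ that minimizes $d(a,b)$. Let $d_x$ denote the graph distance in $\pi(x)$. For $N\ge1$, link two contacts $(a,b)$ and $(a',b')$ when $d_x(a,a')\le N$ and $d_x(b,b')\le N$. This defines a locally finite graph, whose components we call \emph{$N$-blocks}. Any finite set of contacts of $(K,K')$ lies in a single $N$-block once $N$ is large.

\begin{lem}\label{blocks}
If the percolation is insertion-tolerant, then almost surely all $N$-blocks are finite, for all $N$.
\end{lem}

\begin{rem}
For Bernoulli percolation, Tim\'ar \cite{tim} proved that two infinite clusters are adjacent at only finitely many places. The lemma has a weaker conclusion, but it holds at every distance and under insertion-tolerance alone. Like Tim\'ar's proof, ours opens edges between the two clusters and then transports mass.
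\end{rem}

\begin{proof}
Assume the contrary. An infinite block contains an infinite injective path. By countability, we can thus fix $N$ and two vertices $a,b\in O$, at some distance $\ell\ge1$, such that the following event $A$ has positive probability: $a\not\lr b$, and there are pairwise distinct pairs $(a_k,b_k)\in O^2$, $k\ge 0$, with
\[
d(a_k,b_k)=\ell,\qquad d_x(a,a_k)\le Nk,\qquad d_x(b,b_k)\le Nk.
\]

Consider the following transport. For each pair $(u,v)\in O^2$ with $d(u,v)=\ell$ and $u\lr v$, pick uniformly a shortest open path from $u$ to $v$, and let $u$ spread a unit mass evenly over the vertices of this path. The total mass sent by $u$ is at most the size of a ball of radius $\ell$. By the Mass Transport Principle, every vertex receives a finite expected mass, hence almost surely a finite mass.

Now fix a path $F$ of length $\ell$ from $a$ to $b$ in $\Gr$. Take a configuration in $A$ and open all the edges of $F$. In the new configuration, $a_k$ and $b_k$ are joined by an open path of length at most $2Nk+\ell$. Every open path between them meets $F$, since they were not connected before. So the vertices of $F$ receive a total mass of at least
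\[
\sum_{k\ge0}\frac1{2Nk+\ell+1}=\infty.
\]
By insertion-tolerance, this occurs with positive probability, a contradiction.
\end{proof}

Given $v\in O$ and $K\ne K'$, define a probability measure $m_N(v,K,K')$ on $O$ as follows. Pick uniformly one of the finitely many contacts of $(K,K')$ whose first coordinate is closest to $v$. Replace it by a uniform contact in its $N$-block, and keep the first coordinate. This construction is invariant, and almost surely
\begin{equation}\label{forget}
\forall u,v\in O,\ \forall K\neq K',\qquad m_N(u,K,K')=m_N(v,K,K')\quad\text{for $N$ large enough.}
\end{equation}

\subsection{Clusters are not co-amenable}

\begin{thm}\label{main}
An insertion-tolerant generalized percolation without long-range order satisfies $h>0$.
\end{thm}

The idea is that selections with small boundary would give almost invariant pairs of distinct clusters. By \eqref{forget}, such pairs give almost invariant vertices, which cannot exist.

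\begin{proof}
Assume that there are selections $\xi_n$ with $\partial\xi_n\to0$. Since $\mu$ is irreducible, the triangle inequality gives
\begin{equation}\label{almost}
\forall u,v\in O,\qquad\Ee\|\xi_n(u)-\xi_n(v)\|_1\underset{n\to\infty}{\longrightarrow}0.
\end{equation}

\emph{Step 1: the selections forget every given cluster.} The number $a_n:=\Ee\,\xi_n(w,\C(w))$ does not depend on $w\in O$. Let $k\ge1$. Two independent copies of $W_m$ are connected with probability $\|M^m\delta\|^2=\tau_{2m}$, which tends to $0$. So we can find deterministic $w_1,\dots,w_k\in O$ with $\sum_{i<j}\Pp[w_i\lr w_j]\le1$. As $\xi_n(\rho)$ is a probability measure,
\[
\sum_{i=1}^k\xi_n(\rho,\C(w_i))\le\max_K\#\{i:w_i\in K\}\le1+\sum_{i<j}1_{w_i\lr w_j}.
\]
Taking expectations and using \eqref{almost}, we get $\limsup_n ka_n\le2$. Since $k$ is arbitrary, $a_n\to0$. By \eqref{almost} again,
\[
\forall w\in O,\qquad \Ee\,\xi_n(\rho,\C(w))\underset{n\to\infty}{\longrightarrow}0.
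\]

\emph{Step 2: two selections that disagree.} Let $\eta\in(0,1)$ and fix $n$ with $\partial\xi_n<\eta$. Choose a finite set $F\subset O$ such that the expected $\xi_n(\rho)$-mass of the clusters avoiding $F$ is less than $\eta/2$. By Step~1, there is $n'$ with $\partial\xi_{n'}<\eta$ and $\sum_{w\in F}\Ee\,\xi_{n'}(\rho,\C(w))<\eta/2$. Then
\begin{equation}\label{disagree}
\Ee\sum_K\xi_n(\rho,K)\,\xi_{n'}(\rho,K)<\eta.
\end{equation}

\emph{Step 3: from pairs of clusters to vertices.} Define a random measure on $O$ by
\[
\zeta_N(v):=\sum_{K\ne K'}\xi_n(v,K)\,\xi_{n'}(v,K')\,m_N(v,K,K').
\]
By \eqref{disagree}, its expected mass exceeds $1-\eta$. For $u,v\in O$, we have
\begin{align*}
\|\zeta_N(u)-\zeta_N(v)\|_1\le{}&\|\xi_n(u)-\xi_n(v)\|_1+\|\xi_{n'}(u)-\xi_{n'}(v)\|_1\\
&+\sum_{K\ne K'}\xi_n(v,K)\,\xi_{n'}(v,K')\,\|m_N(u,K,K')-m_N(v,K,K')\|_1.
\end{align*}
By \eqref{forget} and dominated convergence, the last sum tends to $0$ in $L^1$ as $N\to\infty$. Hence $\Ee\|\zeta_N(W_0)-\zeta_N(W_1)\|_1<3\eta$ for some $N$.

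Average $\zeta_N(v)$ over $x$ and divide by its expected mass. The result is an invariant Markov kernel $\zeta$ on $O$ with
\[
\Ee\|\zeta(W_0,\cdot)-\zeta(W_1,\cdot)\|_1<\frac{3\eta}{1-\eta}.
\]
Since $\eta$ is arbitrary, Theorem~\ref{reiter} shows that $\G$ is amenable, a contradiction.
\end{proof}

A first consequence is that the entropy of the cluster reached by the walk grows linearly.

\begin{coro}\label{entropy}
Under the assumptions of Theorem~\ref{main}, the conditional entropy $H_n$ of $\C(W_n)$ given $x$ is at least $nh^2/2$.
\end{coro}

\begin{proof}
Set $\xi_n:=M^n\delta$. The difference $H_{n+1}-H_n$ is the expected relative entropy of $\xi_n(W_1)$ with respect to $\xi_{n+1}(W_0)$. By Pinsker's inequality, it is at least $\Delta^2/2$, where $\Delta:=\Ee\|\xi_n(W_1)-\xi_{n+1}(W_0)\|_1$. By reversibility, the selection $(\xi_n+\xi_{n+1})/2$ has boundary at most $\Delta$. Thus $\Delta\ge h$.
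\end{proof}

\subsection{Exponential decay}

\begin{thm}\label{decay}
Consider an insertion-tolerant generalized percolation such that $\G\acts(X,\Pp)$ has spectral gap, for instance an insertion-tolerant factor of i.i.d. Then either there is long-range order, or there is $\kappa>0$ such that
\[
\forall n\ge0,\qquad\Pp[W_0\lr W_n]\le e^{-\kappa n}.
\]
In the transitive case, the second alternative holds whenever $\Pp[N_\infty=1]=0$.
\end{thm}

\begin{proof}
Assume that there is no long-range order. By \eqref{energy}, it suffices to prove that $\|M\|<1$. Suppose not. Since $M$ is self-adjoint and $|\langle M\xi,\xi\rangle|\le\langle M|\xi|,|\xi|\rangle$, there are non-negative unit vectors $\xi_n\in\mathcal H$ with
\[
\Ee\|\xi_n(W_0)-\xi_n(W_1)\|_2^2\longrightarrow0.
\]
Set $f_n(v):=\|\xi_n(v)\|_2$. We have $\Ee f_n(\rho)^2=1$, and \eqref{poincare} gives $\operatorname{Var}f_n(\rho)\to0$. As $f_n\geq 0$, it follows that $f_n(\rho)\to1$ in $L^2$.

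Define a selection by $\xi_n'(v,K):=\xi_n(v,K)^2/f_n(v)^2$ if $f_n(v)>0$, and $\xi_n'(v):=\delta(v)$ otherwise. When $f_n(u)$ and $f_n(v)$ are positive, the Cauchy--Schwarz inequality yields
\[
\|\xi'_n(u)-\xi'_n(v)\|_1\le2\left\|\frac{\xi_n(u)}{f_n(u)}-\frac{\xi_n(v)}{f_n(v)}\right\|_2\le\frac{4\,\|\xi_n(u)-\xi_n(v)\|_2}{f_n(u)}.
\]
So $\|\xi'_n(W_0)-\xi'_n(W_1)\|_1$ tends to $0$ in probability. It is bounded by $2$, hence $\partial\xi_n'\to0$. This contradicts Theorem~\ref{main}. The last assertion follows from Proposition~\ref{lro}.
\end{proof}

\begin{rem}
By the Edwards--Sokal coupling, the two-point function of the free Ising or Potts model is the connection probability of the free random-cluster measure. So, at any temperature, its average along the walk either stays bounded below or decays exponentially.
\end{rem}

For Bernoulli percolation, set
\[
\kappa(p):=-\log\ \sup_{n\ge1}\ \Pp_p[W_0\lr W_{2n}]^{1/2n}.
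\]
By the spectral theorem, this supremum is a limit, and $\Pp_p[W_0\lr W_n]\le e^{-\kappa(p)n}$ for all $n$. One can think of $1/\kappa(p)$ as a correlation length.

\begin{coro}[Sharpness of the uniqueness transition]\label{bernoulli}
Consider Bernoulli percolation on a non-amenable unimodular transitive graph, with $p\in(0,1]$.
\begin{enumerate}
\item We have $\kappa(p)=0$ if and only if there is $\Pp_p$-almost surely a unique infinite cluster. In particular, $p_u=\sup\{p:\kappa(p)>0\}$.
\item There is a unique infinite cluster at $p_u$ if and only if $\kappa(p)\to0$ as $p\uparrow p_u$.
\item If $p<p_u$, there is $c>0$ such that, with probability at least $1-e^{-cn}$, every path from $W_0$ to $W_n$ contains more than $cn$ closed edges.
\end{enumerate}
\end{coro}

\begin{proof}
If the infinite cluster is unique, Harris' inequality gives $\Pp_p[u\lr v]\ge\Pp_p[|\C(\rho)|=\infty]^2>0$ for all $u$ and $v$, so $\kappa(p)=0$. The converse is Theorem~\ref{decay}.

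Each function $p\mapsto\Pp_p[W_0\lr W_{2n}]$ is non-decreasing, and it is left-continuous because paths are finite. The same then holds for $e^{-\kappa(p)}$. The second assertion follows from the first.

For the third, take $p'\in(p,p_u)$. One obtains $\Pp_{p'}$ from $\Pp_p$ by opening each closed edge with probability $s:=(p'-p)/(1-p)$. If $D_n$ is the least number of closed edges on a path from $W_0$ to $W_n$, then
\[
s^{cn}\,\Pp_p[D_n\le cn]\le\Pp_{p'}[W_0\lr W_n]\le e^{-\kappa(p')n}.
\]
It remains to take $c$ small.
\end{proof}

\subsection{Ergodicity cannot replace spectral gap}

Let $\G$ be the free group $\langle a,b\rangle$ with its standard Cayley graph, and let $\chi:\G\to\Z$ be the morphism sending $a$ and $b$ to $1$. Let $(q_i)_{i\in\Z}$ be i.i.d.\ uniform in $(1/2,1)$. Given these, open the edges $\{\gamma,\gamma a\}$ and $\{\gamma,\gamma b\}$ independently, with probability $q_{\chi(\gamma)}$.

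This percolation is invariant, ergodic and insertion-tolerant. It dominates $\Pp_{1/2}$, so with positive probability a given edge is closed and separates two infinite clusters. Hence $N_\infty=\infty$ almost surely, and Corollary~\ref{entropy} applies.

Yet $\tau_n$ does not decay exponentially. Given $L\geq 1$ and $\eta\in(0,1/2)$, require that $q_i>1-\eta$ for $|i|\le L$, that the simple random walk $\chi(W_k)$ stays in $[-L,L]$ up to time $n$, and that the edges it crosses are open. This gives
\[
\tau_n\ge(2\eta)^{2L+1}\Big(\cos\frac{\pi}{2L+2}\Big)^n(1-\eta)^n,
\]
so that $\tau_n^{1/n}\to1$.

\subsection{A lemma on rare events}

\textsc{In the last two subsections, $\G$ is a non-amenable finitely generated group, $\Gr$ is one of its Cayley graphs, $\rho=1$, and $(W_n)$ is simple random walk.}

\vspace{0.3cm}

Let $X$ carry independent Brownian motions $(B^e_t)_{t\in[0,1]}$ indexed by $e\in E$. We obtain uniform labels $U_e$ from the variables $B_1^e$, so that all the $\pi_p$ are defined on $X$. Let $\mathcal K$ be the real Hilbert space $L^2([0,1];\ell^2(E))$. Edge stabilizers being finite, $\mathcal K$ embeds in a multiple of the regular representation. For a map $\varphi:A\to\mathcal K$, where $A\subset X$, define $\gamma\varphi$ on $\gamma A$ by $(\gamma\varphi)(x):=\gamma\cdot\varphi(\gamma^{-1}x)$.

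\begin{lem}\label{rare}
Let $A\subset X$ be an event with $0<\Pp[A]<1$, and set $L:=\log(1/\Pp[A])$. There is a measurable map $\varphi$ from $A$ to the unit sphere of $\mathcal K$ such that
\[
\forall\gamma\in\G,\qquad\int_{A\cap\gamma A}\|\varphi-\gamma\varphi\|^2\,d\Pp\le\frac{44\,\Pp[A]}{L}.
\]
\end{lem}

\begin{rem}
The map $\varphi$ is the direction of the F\"ollmer drift of $A$, whose entropy identities are classical \cite{fol,leh}. The lemma is related to the theorem of Chifan and Ioana \cite{ci} and to the study of sparse factors of i.i.d.\ in \cite{cmp,fra}.
\end{rem}

\begin{proof}
Let $(\mathcal F_t)$ be the Brownian filtration. For an event $A$ of positive probability, the martingale $Y^A_t:=\Pp[A\mid\mathcal F_t]$ is continuous, and on $A$ it stays positive. By martingale representation, on $A$ we can write
\[
dY^A_t=Y^A_t\,\langle u^A_t,dB_t\rangle
\]
with $u^A\in\mathcal K$. Uniqueness of the representation gives $u^{\gamma A}=\gamma u^A$.

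Let $A'\subset A$ have positive probability. By Girsanov's theorem, $\widetilde B_t:=B_t-\int_0^tu^{A'}_s\,ds$ is a family of independent Brownian motions under $\Pp[\,\cdot\mid A']$. It\^o's formula gives, on $A'$,
\begin{equation}\label{ito}
\log\frac{Y_t^{A'}}{Y_t^{A}}=\log\frac{\Pp[A']}{\Pp[A]}+\int_0^t\langle u_s^{A'}-u_s^{A},d\widetilde B_s\rangle+\frac12\int_0^t\|u^{A'}_s-u^A_s\|_2^2\,ds.
\end{equation}
The left-hand side is non-positive, and it vanishes at $t=1$. Stop when the last integral reaches a level $T$, take expectations, and let $T\to\infty$. We get
\begin{equation}\label{drift}
\Ee\big[\|u^{A'}-u^A\|^2\bigm| A'\big]\le2\log\frac{\Pp[A]}{\Pp[A']}.
\end{equation}

First apply this to the inclusion $A\subset X$, for which $u^X=0$. At $t=1$, identity \eqref{ito} reads $L=Z+\frac12\|u^A\|^2$, where $Z$ is the stochastic integral. By \eqref{drift}, $\Ee[Z^2\mid A]\le2L$. Therefore
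\[
\Pp\big[\|u^A\|^2<L\bigm| A\big]\le8/L.
\]
Next take $A':=A\cap\gamma A$, which we may assume to have positive probability. It is contained in both $A$ and $\gamma A$, so \eqref{drift} yields
\[
\int_{A'}\|u^A-u^{\gamma A}\|^2\,d\Pp\le8\,\Pp[A']\log\frac{\Pp[A]}{\Pp[A']}\le3\,\Pp[A].
\]

Set $\varphi:=u^A/\|u^A\|$, taking a fixed unit vector where $u^A=0$. On $A'$, the quantity $\|\varphi-\gamma\varphi\|^2$ is at most $4\|u^A-u^{\gamma A}\|^2/L$ where $\|u^A\|^2\ge L$, and at most $4$ elsewhere. Its integral is thus at most $(12+32)\,\Pp[A]/L$.
\end{proof}

\subsection{The uniqueness threshold}

\begin{thm}\label{threshold}
Let $\G$ be a non-amenable finitely generated group with no tempered cohomology. On every Cayley graph of $\G$, we have $\Pp_{p_u}[N_\infty=1]=0$. In particular, $p_u<1$, and $\kappa(p)\ge\kappa(p_u)>0$ for all $p\le p_u$.
\end{thm}

By Theorem~\ref{main}, there are nearly optimal ways of choosing a cluster below $p_u$. We show that uniqueness at $p_u$ would allow a majority vote to improve on them. The passage to a rescaled limit cocycle follows a classical method; see \cite[Chapter 3]{bhv}.

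\begin{proof}
A \emph{choice} at level $p$ is an equivariant Borel map $\theta$ that assigns to each $(x,v)$ a cluster $\theta(v)$ of $\pi_p(x)$. Set
\[
\eps(\theta):=\Pp[\theta(W_0)\ne\theta(W_1)],
\]
and let $\eps(p)$ be the infimum of $\eps(\theta)$ over the choices at level $p$. A choice defines a selection with boundary $2\eps(\theta)$. By Proposition~\ref{lro} and Theorem~\ref{main},
\begin{equation}\label{positive}
\forall p\in(0,p_u),\qquad\eps(p)>0.
\end{equation}

Assume that there is a unique infinite cluster at $p_u$. Enumerate $\G$, and attach to each $v$ the first vertex $v\gamma$ that lies in this cluster. Let $\theta_p(v)$ be the $\pi_p$-cluster of that vertex. The vertices attached to $W_0$ and $W_1$ are joined by a finite path with labels less than $p_u$. Hence $\eps(\theta_p)\to0$ as $p\uparrow p_u$. Using \eqref{positive}, we can pick $p_k\uparrow p_u$ and choices $\theta_k$ at level $p_k$ such that $\eps_k:=\eps(\theta_k)$ satisfies
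\begin{equation}\label{optimal}
0<\eps_k\le2\eps(p_k)\qquad\text{and}\qquad\eps_k\to0.
\end{equation}

\emph{Step 1: a limit cocycle.} Let $\mathcal L_k$ be the Hilbert space of all Borel functions $F(x,K)$, where $K$ is a cluster of $\pi_{p_k}(x)$, such that $\Ee\sum_K|F(x,K)|^2<\infty$. The group acts unitarily by $\gamma F(x,K):=F(\gamma^{-1}x,\gamma^{-1}K)$. Let $F_k$ be the indicator of $K=\theta_k(1)$, so that $\gamma F_k$ is the indicator of $K=\theta_k(\gamma)$. Set
\[
b_k(\gamma):=\frac{\gamma F_k-F_k}{\sqrt{\eps_k}}.
\]
A union bound along a geodesic shows that $\|b_k(\gamma)\|^2=2\,\Pp[\theta_k(1)\ne\theta_k(\gamma)]/\eps_k$ is bounded in $k$, for each $\gamma$. Passing to a subsequence, we may assume that all inner products $\langle b_k(\gamma),b_k(\eta)\rangle$ converge. Their limits define a Hilbert space, spanned by vectors $b(\gamma)$. The formula $\sigma(\gamma)b(\eta):=b(\gamma\eta)-b(\gamma)$ defines a unitary representation $\sigma$ on it, for which $b$ is a cocycle.

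\emph{Step 2: $\sigma$ is tempered.} Let $\beta=\sum c_\gamma b(\gamma)$ be a finite linear combination, and set $\beta_k:=\sum c_\gamma b_k(\gamma)$. Fix a ball around $1$, of radius at least $1$, that contains the support of $(c_\gamma)$. Let $A_k$ be the event that $\theta_k$ is not constant on this ball. For some constant $C_1$ independent of $k$, we have
\[
\eps_k\le\Pp[A_k]\le C_1\eps_k\qquad\text{and}\qquad\|\beta_k(x,\cdot)\|_2^2\le\frac{C_1}{\eps_k}\,1_{A_k}(x).
\]
For $k$ large, let $\varphi_k$ be given by Lemma~\ref{rare} for $A_k$. Define $\hat\beta_k\in\mathcal L_k\otimes\mathcal K$ by $\hat\beta_k(x,K):=\beta_k(x,K)\varphi_k(x)$ on $A_k$, and by $0$ elsewhere. It has the same norm as $\beta_k$, and for every $\gamma$,
\[
\big|\langle\gamma\hat\beta_k,\hat\beta_k\rangle-\langle\gamma\beta_k,\beta_k\rangle\big|
\le\frac{C_1}{2\eps_k}\int_{A_k\cap\gamma A_k}\|\varphi_k-\gamma\varphi_k\|^2\,d\Pp
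\le\frac{22\,C_1^2}{\log(1/\Pp[A_k])}\longrightarrow0.
\]
By Fell's absorption principle, $\mathcal L_k\otimes\mathcal K$ is tempered. Hence, for $f\in\mathbb C[\G]$,
\[
\|\sigma(f)\beta\|=\lim_k\|f\cdot\hat\beta_k\|\le\|\lambda(f)\|\,\|\beta\|.
\]
Such vectors $\beta$ are dense, so $\sigma$ is tempered. By hypothesis, there is a vector $z$ such that $b(\gamma)=\sigma(\gamma)z-z$ for all $\gamma$.

\emph{Step 3: smoothing.} Fix $n\ge1$, and let $\nu_n$ be the law of $W_n$. Let $\xi_k(v)$ be the law of $\theta_k(vW_n)$ given $x$. Thus $\xi_k(v)=\sum_\gamma\nu_n(\gamma)\,v\gamma F_k$, and for every $s\in\G$,
\[
\xi_k(s)-\xi_k(1)=\sqrt{\eps_k}\,\sum_\gamma\nu_n(\gamma)\big(b_k(s\gamma)-b_k(\gamma)\big).
\]
Set $\mathcal E_k:=\Ee\|\xi_k(W_0)-\xi_k(W_1)\|_2^2$. Since $\|\sigma(\nu_n)\|\le\|\lambda(\nu_n)\|=r^n$, we obtain
\begin{equation}\label{smooth}
\lim_k\frac{\mathcal E_k}{\eps_k}=\sum_s\nu_1(s)\,\big\|(\sigma(s)-1)\sigma(\nu_n)z\big\|^2\le4r^{2n}\|z\|^2.
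\end{equation}

\emph{Step 4: the vote.} Set $g_k(v):=1-\max_K\xi_k(v,K)$. We have
\[
\Ee g_k(1)\le\Pp[\theta_k(W_n)\ne\theta_k(W_0)]\le n\eps_k
\quad\text{and}\quad
|g_k(u)-g_k(v)|\le\|\xi_k(u)-\xi_k(v)\|_2.
\]
The spectral gap inequality \eqref{poincare} for $X$ thus gives $\Ee g_k(1)^2\le n^2\eps_k^2+C\mathcal E_k$.

Define a new choice $\theta'_k$ at level $p_k$. If $g_k(v)<1/4$, let $\theta_k'(v)$ be the unique cluster of $\xi_k(v)$-mass larger than $3/4$. Otherwise, let $\theta'_k(v):=\theta_k(v)$. If $\theta_k'(u)\ne\theta'_k(v)$, then $g_k(u)\ge1/4$, or $g_k(v)\ge1/4$, or $\|\xi_k(u)-\xi_k(v)\|_2\ge1/2$. By Markov's inequality,
\[
\eps(\theta_k')\le32\,\Ee g_k(1)^2+4\mathcal E_k\le32n^2\eps_k^2+(32C+4)\,\mathcal E_k.
\]
Together with \eqref{smooth}, this yields
\[
\limsup_k\frac{\eps(\theta'_k)}{\eps_k}\le4(32C+4)\,r^{2n}\|z\|^2.
\]
Neither $C$ nor $z$ depends on $n$, and $r<1$. So the right-hand side is less than $1/2$ for $n$ large. But \eqref{optimal} gives $\eps(\theta_k')\ge\eps(p_k)\ge\eps_k/2$ for all $k$, a contradiction.

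Thus there is no uniqueness at $p_u$. Since there is uniqueness at $p=1$, we have $p_u<1$. The claim on $\kappa$ follows from Corollary~\ref{bernoulli} and monotonicity.
\end{proof}

\end{document}
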